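\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\def\lk{\operatorname{lk}} \def\Z{\mathbb Z} \def\E{\mathbb E}
\def\TT{\mathcal T} \def\MM{\mathcal M} \def\wD{\widetilde\Delta}

\title{Commensurability in two-dimensional right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the two-dimensional right-angled Artin groups up to commensurability. To a connected triangle-free graph we attach a finite structure made of walls, branches and chambers. We show that two groups are commensurable if and only if their structures fold onto a common one in such a way that an explicit linear system has a positive solution. Consequently there is an algorithm deciding whether a two-dimensional right-angled Artin group is commensurable with another given right-angled Artin group. For groups defined by trees, the criterion says that two weighted trees cover a common one.
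\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$. Its \emph{right-angled Artin group} is
\[
A[\Gamma]=\langle V\mid uv=vu \text{ whenever $u$ and $v$ are adjacent}\rangle .
\]
Here $\Gamma$ is the commutation graph, not the Coxeter graph. The group has cohomological dimension at most two exactly when $\Gamma$ is triangle-free. A \emph{commensuration} between two groups is an isomorphism between finite index subgroups, and the groups are \emph{commensurable} if there is one.

The classification of Artin groups up to commensurability is known only in special cases. Crisp \cite{Cr} treated some groups of large type. Cumplido and Paris \cite{CP} reduced the spherical case to irreducible groups of equal rank and compared all but six pairs, two of which were then compared by Soroko \cite{So}. They also point out that most work on the problem concerns right-angled groups. These are isomorphic only if their graphs are \cite{Dr}, but commensurability has been understood only for particular families.
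\begin{itemize}
\item Graphs without leaves, triangles or squares were studied by Bestvina, Kleiner and Sageev \cite{BKS}, who also exclude separating stars, and by Kim and Koberda \cite{KK}.
\item Huang \cite{H1,H2} treated the groups with finite outer automorphism group, and several further families in which commensurability agrees with quasi-isometry.
\item All trees of diameter at least $3$ give quasi-isometric groups, by Behrstock and Neumann \cite{BN}. Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ1,CKZ2} showed that there are infinitely many commensurability classes among them, and determined the classes of trees of diameter $4$ and of paths.
\end{itemize}
The method of \cite{CKZ1,CKZ2} gives a linear system whose solvability is necessary for commensurability. To our knowledge no necessary and sufficient condition was available, even for trees.

In this article we solve the problem for all triangle-free graphs. Leaves, squares, longer cycles and separating stars may all occur together. We do not treat dimension three or more.

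Several ingredients come from earlier work. The graph $\wD$ below is a variant of the extension graph of \cite{KK}. Branches at separating stars play a central role in \cite{H2}. The counting of orbits with multiplicities follows \cite{CKZ1}. Our model complexes are related to the blow-ups of Charney, Stambaugh and Vogtmann \cite{CSV}. Havens are borrowed from Seymour and Thomas \cite{ST}, and the common cover is built in the spirit of Leighton \cite{Le}.

\section{Statements}

Our main result is the following.

\begin{theorem}\label{algorithm}
There is an algorithm which, given a finite triangle-free graph $\Gamma$ and a finite graph $\Gamma'$, decides whether $A[\Gamma]$ and $A[\Gamma']$ are commensurable.
\end{theorem}

It rests on an explicit criterion, for which we need some definitions. A set of vertices is identified with the full subgraph it spans. We call $\Gamma$ \emph{admissible} if it is finite, connected, triangle-free, and has at least three vertices. Let $\Gamma$ be admissible and $G=A[\Gamma]$.

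\medskip\noindent\textbf{The reduced graph.}
For $X\subset V$, let $F_X=\langle X\rangle$ and let $X^\perp$ be the set of vertices adjacent to every vertex of $X$. A set $A$ is \emph{closed} if $A$ and $A^\perp$ are non-empty and $A=A^{\perp\perp}$. The \emph{reduced graph} $\Delta$ has the closed sets as vertices, with $A$ adjacent to $B$ when $B\subset A^\perp$. It is connected and triangle-free. Put $\bar v=\{v\}^{\perp\perp}$. Then $u,v$ are adjacent if and only if $\bar u,\bar v$ are. So $G$ is the graph product over $\Delta$ of the free groups on the (possibly empty) sets $\{v\mid\bar v=A\}$. For $X\subset\Delta$ we write $G_X=\langle v\mid \bar v\in X\rangle$. A vertex $v$ is \emph{cyclic} if $\{v\}$ is closed, and then we identify it with $\{v\}$.

\medskip\noindent\textbf{Walls and chambers.}
Let $\Theta$ be a connected triangle-free graph with at least one edge, finite or not. For $X\subset\Theta$, let $\lk(X)$ be the set of common neighbours of $X$. Let $\partial X$ be the set of vertices outside $X$ having a neighbour in $X$.

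A \emph{wall} is a set $S=\partial C$, where $C$ is a component of $\Theta\setminus\lk(a)$ for some vertex $a$. Taking $C=\{a\}$ shows that $\lk(a)$ is a wall. A \emph{branch} at $S$ is a component of $\Theta\setminus S$ with boundary $S$. A wall $S$ \emph{crosses} a wall $T$ if $\lk(S)\subset T$ and $T$ meets every branch at $S$.

A \emph{haven} $c$ chooses a component $c(U)$ of $\Theta\setminus U$ for each wall $U$, so that any two chosen components \emph{touch}, that is, intersect or are joined by an edge. If $\Theta$ is finite, its havens are called \emph{chambers}. A wall $S$ and a haven $c$ are \emph{incident} if $c(U)$ meets $S$ for every wall $U\not\supset S$. If $c$ and $d$ are incident to $S$, their \emph{splice} $c*_Sd$ agrees with $c$ on the walls containing $S$ and with $d$ on the others. Lemma~\ref{havens} shows that it is a haven and that $c(S)$ is a branch.

For a wall $S$ of $\Delta$ and a branch $C$ at $S$, put
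\[
Q_S=G_{\lk(S)},\qquad Q_C=\begin{cases}Q_S&\text{if }|C|=1,\\ G_{C\cap\lk(S)}&\text{otherwise.}\end{cases}
\]
We have $Q_S=F_a$ for the closed set $a=\bigcap_{B\in S}B^\perp$, so these groups are free. The set $\lk(S)$ is stable under passing to closed subsets, and so is $C\cap\lk(S)$ if $|C|>1$. Hence, if $Q_S$ or $Q_C$ is infinite cyclic, it is generated by a cyclic vertex. The \emph{kind} of $C$ records whether $|C|=1$, and whether each of $Q_S$, $Q_C$ is trivial, infinite cyclic or non-abelian.

\medskip\noindent\textbf{Morphisms and densities.}
A \emph{morphism} $\theta$ between reduced graphs sends walls to walls, chambers to chambers, and branches at $S$ to branches of the same kind at $\theta(S)$. It must satisfy two conditions.
\begin{itemize}
\item[(M1)] For every chamber $c$, it gives a bijection from the walls incident to $c$ to those incident to $\theta(c)$. This bijection and its inverse preserve inclusion and crossing, and $\theta(c(S))=\theta(c)(\theta(S))$ for these walls.
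\item[(M2)] $\theta(c*_Sd)=\theta(c)*_{\theta(S)}\theta(d)$.
\end{itemize}
A \emph{length function} gives a positive number $\ell(v)$ to each cyclic vertex. The \emph{volume} $\nu(Q)$ of one of the free groups above is $1$ if $Q$ is trivial, $\ell(v)$ if $Q=\langle v\rangle$, and $\operatorname{rank}(Q)-1$ otherwise. We write $\nu(S)=\nu(Q_S)$ and $\nu(C)=\nu(Q_C)$. The \emph{density} of a branch $C$ at $S$ with respect to a morphism $e$ is
\[
\delta(C)=\frac1{\nu(S)}\sum_{C'}\nu(C'),
\]
where $C'$ runs over the branches at $S$ with $e(C')=e(C)$.

\begin{theorem}\label{criterion}
Let $\Gamma_1,\Gamma_2$ be admissible, with reduced graphs $\Delta_1,\Delta_2$. Then $A[\Gamma_1]$ and $A[\Gamma_2]$ are commensurable if and only if there are a reduced graph $\Delta_0$, morphisms $e_i\colon\Delta_i\to\Delta_0$, and length functions on $\Gamma_1$ and $\Gamma_2$, such that:
\begin{itemize}
\item[(a)] for each $i$ and each chamber $c$ of $\Delta_i$, there is a morphism $\sigma\colon\Delta_0\to\Delta_i$ with $\sigma e_i(c)=c$ and $e_i\sigma e_j=e_j$ for $j=1,2$;
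\item[(b)] any two branches of $\Delta_1\sqcup\Delta_2$ with the same image have the same density.
\end{itemize}
One can always take $\Delta_0=\Delta_1$.
\end{theorem}

Condition (b) is a homogeneous rational linear system in the lengths, together with some equalities between rational numbers. Indeed, if $Q_C$ is infinite cyclic and $Q_S$ is not, then $\delta(C)$ is a linear form in $\ell$. If $Q_S$ is cyclic and $Q_C$ is trivial, then $1/\delta(C)$ is a linear form in $\ell$. We call these branches \emph{variable}, and denote the linear form by $\Lambda_C$. For all other branches $\delta(C)$ does not depend on $\ell$. In particular, the lengths may be taken to be integers.

For a tree $T$, let $T^\circ$ be the subtree of vertices of degree at least two. Let $O$ be a finite tree with a number $\lambda_{IJ}>0$ on each oriented edge $(I,J)$. We say that $T$ \emph{covers} $(O,\lambda)$ if there are a graph homomorphism $e\colon T^\circ\to O$ and positive numbers $\ell(w)$, $w\in T^\circ$, such that
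\[
\sum_{w\in T^\circ\text{ adjacent to }v,\ e(w)=J}\ell(w)=\lambda_{e(v)J}\,(\deg_T v-1)
\]
for every $v\in T^\circ$ and every neighbour $J$ of $e(v)$.

\begin{theorem}\label{trees}
Let $T,T'$ be finite trees of diameter at least $3$. Then $A[T]$ and $A[T']$ are commensurable if and only if $T$ and $T'$ cover a common $(O,\lambda)$.
\end{theorem}

For example, let $O$ be the path $I,J,K$, with $\lambda_{KJ}=2$ and the other three numbers equal to $1$. The path with six edges covers it, with inner vertices sent to $I,J,K,J,I$ and all lengths $1$. So does the tree with $T^\circ=O$ and degrees $3,2,2$, with lengths $1,2,1$. This recovers one of the commensurations of \cite{CKZ2}.

The proofs are organized as follows. In Section~\ref{s3} we build a model of $G$ whose vertices are the chambers. In Section~\ref{s4} we show that commensurations induce morphisms. In Section~\ref{s5} we obtain $e_i$ from a composite of such morphisms with smallest image, and the lengths from a Perron--Frobenius eigenvector. In Section~\ref{s6} we build a common cover as a fibre product of models. Theorems~\ref{algorithm} and~\ref{trees} are deduced in Section~\ref{s7}.

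\section{Technical results on walls and chambers}\label{s3}

In this section $\Theta$ is any connected triangle-free graph with an edge. Every wall is non-empty, contains no edge, and has a common neighbour.

\begin{lemma}\label{walls}
Let $S,T$ be walls.
\begin{itemize}
\item[(1)] Each component $D$ of $\Theta\setminus S$ is a branch at a wall $\partial D\subset S$.
\item[(2)] Crossing is symmetric. If $T$ meets two components of $\Theta\setminus S$, then $T$ crosses $S$.
\item[(3)] Suppose that $S$ crosses $T$. Then every wall containing $S$ crosses $T$. No wall contains both $S$ and $T$, and no wall crosses both.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $a\in\lk(S)$. If $\partial D\neq S$, then $a\notin D$. So $D$ avoids $\lk(a)$ and is a component of $\Theta\setminus\lk(a)$.

(2) If $T$ meets two components of $\Theta\setminus S$, then $S$ meets every connected set adjacent to all the vertices of $T$. So $T$ crosses $S$. Now let $S$ cross $T$. If $S$ is not the link of a vertex, it has at least two branches, and the previous case applies. If $S=\lk(a)$, then $a\in T$. So $\lk(T)\subset S$, and each branch at $T$ contains a neighbour of $a$.

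(3) The first assertion follows from the definition of ``$T$ crosses $S$''. Since $\lk(S)\subset T$, the set $S\cup T$ contains an edge and $S\cap T=\emptyset$. A wall $U$ crossing both would satisfy $\lk(U)\subset S\cap T$.
\end{proof}

Note that $\lk(A)$ crosses $\lk(B)$ if and only if the vertices $A$ and $B$ are adjacent. Let $\Omega_S$ be the set of havens incident to $S$. Let $L_S$ be the set of their restrictions to the walls containing $S$, and $R_S$ the set of their restrictions to the other walls.

\begin{lemma}\label{havens}
Let $c\in\Omega_S$.
\begin{itemize}
\item[(1)] If $U\supset S$, then $\partial c(U)\supset S$.
\item[(2)] $\Omega_S$ is closed under splicing, so $\Omega_S=L_S\times R_S$.
\item[(3)] If $T\supset S$, the incidence of $T$ and $c$ depends only on the $L_S$-part of $c$. If $T$ crosses $S$, it depends only on the $R_S$-part.
\item[(4)] If $\Theta$ is finite, every chamber $d$ is determined by the branches $d(T)$ with $T$ incident to $d$.
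\end{itemize}
\end{lemma}

\begin{proof}
Distinct components of the complement of a wall do not touch. So $d(\partial d(U))=d(U)$ for every haven $d$.

(1) The value of $c$ at the wall $\partial c(U)$ avoids $S$, so this wall contains $S$.

(2) By (1), $c(U)$ touches every set meeting $S$ when $U\supset S$.

(3) Let $T\supset S$. If $U\not\supset S$, then $c(U)$ meets $S$, hence $T$. Now let $T$ cross $S$. If $U\supset S$, then $T$ crosses $\partial c(U)$, so it meets $c(U)$.

(4) Given $U$, choose a value $C$ of $d$ which is minimal among those contained in $d(U)$, and put $T=\partial C$. If $d(W)$ avoids $T$, then $d(W)\subset C$ since they touch. So $d(W)=C$ and $T\subset W$. Thus $T$ is incident to $d$. Finally, $d(U)$ is the component containing any incident branch that avoids $U$.
\end{proof}

An edge $AB$ defines an \emph{edge haven}, whose value at $U$ is the component containing $A$ or $B$. It is incident to every wall $S$ with $B\in S\subset\lk(A)$. Its $L_S$-part $y_A$ is the only element of $L_S$ with value $\{A\}$ at $\lk(A)$.

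For a branch $C$ at $S$, put $L_C=\{y\in L_S\mid y(S)=C\}$. We call $C$ \emph{terminal} if $|C|=1$ or $C\cap\lk(S)=\emptyset$. In that case $C$ avoids every wall containing $S$, so $L_C$ has at most one element.

\medskip\noindent\textbf{Systems.}
A \emph{system} is a finite set $\Omega$ of tuples indexed by a set $J$, with a finite set of \emph{labels}. The labels carry a strict partial order $\prec$ and a symmetric relation $\perp$. Each label $p$ has subsets $\Omega_p\subset\Omega$ and $J_p\subset J$, and we require the following.
\begin{itemize}
\item[(S1)] $\Omega_p=L_p\times R_p$, where $L_p$ and $R_p$ are its projections to $J_p$ and $J\setminus J_p$. The sets $L_p\times\{r\}$ are the \emph{$p$-panels}.
\item[(S2)] If $q\prec p$, then $J_q\subset J_p$, and $\Omega_p\cap\Omega_q$ is a union of $q$-panels of the form $L'\times R_p$.
\item[(S3)] If $p\perp q$, then $J_p\cap J_q=\emptyset$ and $\Omega_p\cap\Omega_q=L_p\times L_q\times R_{pq}$ for some $R_{pq}$. Moreover $p'\perp q$ for all $p'\prec p$.
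\end{itemize}
By the two lemmas, the chambers of a finite $\Theta$ form a system. The labels are the walls, $T\prec S$ means $T\supsetneq S$, and $\perp$ is crossing.

\emph{Edge data} $E$ consist of a finite set $E_p$ of oriented edges with endpoints in $L_p$ for each label $p$. They define a square complex $Z(\Omega,E)$ with vertex set $\Omega$. Its edges labelled $p$ are indexed by $E_p\times R_p$, and for $p\perp q$ it has squares indexed by $E_p\times E_q\times R_{pq}$.

Let $X_p^-$ be the graph on $L_p$ formed by the edges with labels $\prec p$ inside a $p$-panel, and let $X_p=X_p^-\cup E_p$. Let $W_p$ be the graph on $R_p$ formed by the edges with labels $\perp p$. There is a natural map $X_p\times W_p\to Z(\Omega,E)$. We call $E$ \emph{connected} if every $X_p$ is connected.

\begin{lemma}\label{slide}
For connected edge data, the homotopy type of $Z(\Omega,E)$ depends only on the numbers $|E_p|$.
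\end{lemma}

\begin{proof}
We change one $E_p$ at a time. The components of $X_q^-$ depend only on the panels, so the data stay connected. The complex is obtained from the part without edges labelled $p$ by attaching a cylinder $[0,1]\times W_p$ for each element of $E_p$. Sliding an end of such an element along another edge of $X_p$ changes its attaching map by a homotopy in $X_p\times W_p$. Any two connected graphs obtained from $X_p^-$ by adding the same number of edges are related by such slides, up to orientation.
\end{proof}

\begin{lemma}\label{switch}
Let $X$ be a finite connected complex obtained from $X^-$ by attaching a set $E$ of edges. A covering of $X^-$ of degree $d$ with $k$ components extends to a connected covering of $X$ if $d|E|\ge k-1$.
\end{lemma}

\begin{proof}
Take an extension with as few components as possible, and suppose that it is disconnected. By the inequality, some new edge does not separate its component. Another component contains a lift of the same edge of $X$. Exchanging the terminal points of these two lifts merges the components.
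\end{proof}

\begin{proposition}\label{model}
Let $\Theta$ be finite, and let $G$ be the graph product over $\Theta$ of free groups of ranks $h(A)\ge0$. The system of chambers has connected edge data with the following properties.
\begin{itemize}
\item[(1)] The associated complex is connected, with fundamental group $G$.
\item[(2)] The components of $X_S^-$ are graphs $X_C$ with non-empty vertex sets $L_C$, one for each branch $C$ at $S$. If $C$ is terminal, $X_C$ is a point. Otherwise its rank is $\sum_{A\in C\cap\lk(S)}h(A)$.
\item[(3)] If $S$ has $b$ branches and $h_S=\sum_{\lk(A)=S}h(A)$, then $|E_S|=b-1+h_S$. So $X_S$ has rank $\sum_{A\in\lk(S)}h(A)$.
\end{itemize}
\end{proposition}

\begin{proof}
Number the walls $S_1,\dots,S_n$ by non-decreasing cardinality. Define \emph{$k$-havens}, and their incidence with arbitrary walls, using only the values at $S_1,\dots,S_k$. By Lemma~\ref{walls}(1), parts (1)--(3) of Lemma~\ref{havens} hold for them. Let $c$ be a $(k-1)$-haven and $T=S_k$.

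\begin{claim}\label{c1}
If $T$ is incident to $c$, the extensions of $c$ are obtained by choosing any branch at $T$. Otherwise $c$ has exactly one extension.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.}
In the first case all values of $c$ meet $T$, so they touch every branch at $T$. A component $D$ with $\partial D\neq T$ differs from $c(\partial D)$, which meets $T$, so it cannot be chosen. In the second case some $c(U)$ lies in a component $D$ of $\Theta\setminus T$. This is the only component touching $c(U)$, and it touches all values of $c$.

\begin{claim}\label{c2}
Let $\mathcal S$ be one wall or two crossing walls, incident to $c$. If $T$ is incident to $c$ and each member of $\mathcal S$ crosses $T$ or lies in $T$, then every extension of $c$ is incident to $\mathcal S$. Otherwise exactly one is.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.}
Suppose that $T$ is not incident to $c$, and keep the notation $c(U)\subset D$. Let $S\in\mathcal S$ with $S\not\subset T$. Either $c(U)$ meets $S$ or $\partial c(U)\supset S$. In both cases $D$ meets $S$.

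Suppose that $T$ is incident to $c$. A wall which crosses $T$ or lies in $T$ imposes no condition. For any other $S\in\mathcal S$, the set $S\setminus T$ lies in one component $D$ of $\Theta\setminus T$. If $\partial D\ne T$, then $S$ meets both $D$ and $c(\partial D)\neq D$. So it crosses $\partial D$, hence $T$, which is excluded. Thus $D$ is a branch at $T$.

Finally, suppose that crossing walls $S,S'$ give different branches. A vertex $a\in\lk(S)\subset S'$ has a neighbour in the first branch and does not lie in it, so $a\in T$. Likewise any $a'\in\lk(S')\subset S$ lies in $T$. This is impossible since $a$ and $a'$ are adjacent. This proves Claim~\ref{c2}.

\medskip
Starting from the empty $0$-haven, the claims show that every $L_C$ is non-empty. Choose $E_S$ so that it becomes a tree when each $L_C$ is collapsed to a point. Let $Y$ be the resulting complex. Define $Y^k$ in the same way from the $k$-havens and the labels $S_1,\dots,S_k$, restricting the endpoints of the edges. Then $Y^0$ is a point and $Y^n=Y$.

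The edges of $Y^k$ labelled $T=S_k$ lie in a subcomplex $\TT\times W$, where $\TT$ is a tree on the branches at $T$ and $W$ is formed by edges with labels crossing $T$. By Claims~\ref{c1} and~\ref{c2}, restriction to $Y^{k-1}$ collapses $\TT\times W$ onto $W$ and is bijective on the remaining cells. For squares, recall that $T$ cannot cross both labels, and that if $T$ contains one label then the value at $T$ is prescribed by the edge. So $Y$ is contractible.

The same induction applies to $X_S$ and $W_S$. At each step some vertices are replaced by trees and every edge lifts, uniquely in the case of $X_S$. So $X_S$ is a tree and $W_S$ is connected.

Now add to $E_{\lk(A)}$ a set of $h(A)$ loops at $y_A$, for each vertex $A$. This attaches the product of a rose with the connected subgraph $\{y_A\}\times W_{\lk(A)}$ of $Y$. It also attaches a product of two roses for each edge $AB$, at the chambers where the two subgraphs meet. Such chambers exist, since the edge haven is one. Van Kampen's theorem gives (1). The graph $X_S$ acquires $h(A)$ loops at $y_A$ for each $A\in\lk(S)$, which gives (2) and (3).
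\end{proof}

\section{Commensurations induce morphisms}\label{s4}

Let $\Gamma$ be admissible. We use the following standard facts; see \cite{Se,CCV,AM}.
\begin{itemize}
\item[(F1)] Roots in $G$ are unique. Let $x\neq1$ be cyclically reduced, with support $X$. Its centralizer is $\Z^2$ if $X$ is a join, and $\langle x_0\rangle\times F_{X^\perp}$ otherwise, where $x_0$ is the primitive root of $x$.
\item[(F2)] $F_X\cap F_Y=F_{X\cap Y}$. We have $gF_Yg^{-1}\subset F_X$ if and only if $Y\subset X$ and $g\in F_XF_{Y^\perp}$. The normalizer of $F_X$ is $F_{X\cup X^\perp}$.
\item[(F3)] The Cayley graph of $G$ is median and the cosets $gF_X$ are convex. The hyperplane dual to the edge from $1$ to $v^{\pm1}$ cuts $gF_X$ if and only if $v\in X$ and $g\in F_{v^\perp}F_X$.
\end{itemize}
Let $\wD$ be the graph whose vertices $x=gA$ are the subgroups $F_x=gF_Ag^{-1}$ with $A$ closed. Two distinct vertices are adjacent if the subgroups commute. By (F1) and (F2), the edges of $\wD$ are the translates of those of $\Delta$. The stabilizer of $A$ is $N_A=F_A\times F_{A^\perp}$, and $F_x$ fixes every neighbour of $x$. We call $A$ the \emph{type} of $gA$.

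\begin{proposition}\label{graph}
A commensuration $\phi$ from $G$ to $G'=A[\Gamma']$, with $\Gamma'$ admissible, induces a $\phi$-equivariant isomorphism $\Phi\colon\wD\to\wD'$ and commensurations from $F_x$ to $F_{\Phi(x)}$.
\end{proposition}

\begin{proof}
Let $H$ be the domain of $\phi$. Call $gA$ \emph{inner} if $|A^\perp|\ge2$. Let $z\in H\setminus\{1\}$ have non-abelian centralizer. After conjugating, $z$ is cyclically reduced with support $X$ and $|X^\perp|\ge2$. The commutator subgroup of its centralizer in $H$ is a non-abelian subgroup of $F_{X^\perp}$ containing an element of full support. By (F1), the centralizer of this subgroup in $H$ is $H\cap F_A$, with $A=X^{\perp\perp}$.

Every inner vertex arises in this way. So $\phi$ matches the subgroups $H\cap F_x$, with $x$ inner, with their analogues in $G'$. By uniqueness of roots, these subgroups determine $x$ and the adjacency relation.

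If $A$ is not inner, then $A^\perp=\{v\}$ with $v$ cyclic, and $v$ is inner because $\Gamma$ is not an edge. Thus $\wD$ is obtained from its inner part by attaching one pendant vertex to each translate of a cyclic vertex, and $\Phi$ extends. For such $A$ we identify $F_A$ with $N_A/\langle v\rangle$, where $N_A$ is the centralizer of $v$. On this quotient $\phi$ induces a commensuration.
\end{proof}

For a wall $S$ of $\Delta$ put $\tilde S=G_S\cdot S$. For a branch $C$ at $S$, let $\tilde C$ be the component of $\wD\setminus\tilde S$ containing $C$.

\begin{proposition}\label{branches}
\hfill
\begin{itemize}
\item[(1)] The walls of $\wD$ are the sets $g\tilde S$. Each is invariant under $F_x$ for each of its vertices $x$. The stabilizer of $\tilde S$ is $N_S=G_S\times Q_S$, and $\lk(\tilde S)=Q_S\cdot\lk(S)$.
\item[(2)] The branches at $\tilde S$ are the sets $q\tilde C$ with $q\in Q_S$. Such a branch determines $C$, and the stabilizer of $\tilde C$ is $G_S\times Q_C$.
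\item[(3)] If $X\subset\Delta$ avoids $C$, then $G_X\cdot X$ avoids $\tilde C$.
\end{itemize}
\end{proposition}

\begin{proof}
A closed subset of $B$ is adjacent to every neighbour of $B$. So $S$ is stable under passing to closed subsets, and $F_B\subset G_S$ for $B\in S$. Together with (F2), this gives the stated properties of the sets $g\tilde S$. It also shows that the link of $A$ in $\wD$ is $\tilde S$ for $S=\lk(A)$. If $C=\{A\}$, then $\tilde C=C$, its stabilizer is $N_S$, and (3) is clear.

Let $\TT$ be the Bass--Serre tree of the amalgam of the groups $G_{S\cup D}$ over $G_S$, where $D$ runs over the components of $\Delta\setminus S$. Its fundamental domain is a star with centre $o$ and leaves $t_D$. For $B\in\Delta$, let $\TT_B=\{t_D\}$ if $B\in D$ and $|D|>1$, and let $\TT_B$ be the whole star otherwise. In the first case $N_B\subset G_{S\cup D}$. So in all cases $\TT(gB)=gN_B\TT_B$ is a subtree, and adjacent vertices have intersecting subtrees.

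If $\TT(x)$ meets $Q_So$, then $x\in\tilde S$ or $\lk(x)\subset\tilde S$. Hence each component of $\wD\setminus\tilde S$ with more than one vertex determines a component of $\TT\setminus Q_So$. Let $C,C'$ be branches at $S$ with more than one vertex, and let $q\in Q_S$. The path from $qt_C$ to $t_{C'}$ lies in the $Q_S$-orbit of the star. So it meets $Q_So$ unless $C=C'$ and $q\in Q_S\cap G_{S\cup C}=Q_C$. Conversely, each generator of $G_S\times Q_C$ fixes a vertex of $C$. Thus $\partial\tilde C=\tilde S$, and the sets $q\tilde C$ are distinguished as in (2). For (3), each vertex of $G_X\cdot X$ has a subtree meeting the $G_X$-orbit of the star without $t_C$. This orbit lies on the side of the edge $ot_C$ containing $o$.

It remains to show that every component $\mathcal D$ of $\wD\setminus\tilde S$ is a translate of some $\tilde D$. Choose $g$ of minimal length such that $g\Delta$ meets $N_S\mathcal D$. We may assume that $g\Delta$ meets $\mathcal D$. Let $D$ be a component of $\Delta\cap g^{-1}\mathcal D$ and let $T=\partial D$. For $B\in T$ we have $gB\in\tilde S$, so $B\in S$ and $g\in G_SF_{B^\perp}$. Minimality gives $g\in F_{B^\perp}$. Thus $T\subset S$ and $g\in G_{\lk(T)}$. If $T=S$, then $g=1$ and $\mathcal D=\tilde D$.

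Suppose that $T\ne S$, and take $a\in\lk(S)$. If $g=1$, then $a\notin D$. If $g\neq1$, its last letter $v^{\pm1}$ satisfies $\bar v\in\lk(T)$, and $\bar v\notin D$ by minimality. In both cases $T$ is a wall, and by the previous paragraph $g\tilde D$ is not the component of $\wD\setminus\tilde T$ containing $a$. The latter contains $\tilde S\setminus\tilde T$. So $g\tilde D$ avoids $\tilde S$ and equals $\mathcal D$. Applying this to links of vertices identifies the walls of $\wD$, and (2) follows.
\end{proof}

For a chamber $c$ of $\Delta$, let $\tilde c(g\tilde U)$ be the component of $\wD\setminus g\tilde U$ containing $c(U)$. This makes sense because the vertices of $g\tilde U$ have types in $U$, and $\tilde c$ is a haven. We call the translates $g\tilde c$ the \emph{chambers} of $\wD$. We give $g\tilde C$ the kind of $C$, so that morphisms to and from $\wD$ are defined.

\begin{proposition}\label{chambers}
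\hfill
\begin{itemize}
\item[(1)] Sending $g\tilde S,g\tilde C,g\tilde c$ to $S,C,c$ defines a morphism $\tau\colon\wD\to\Delta$.
\item[(2)] The map $\Phi$ of Proposition~\ref{graph} is a morphism.
\item[(3)] Call a morphism $s\colon\Delta\to\wD$ a \emph{section} if $\tau s=\mathrm{id}$. Every chamber lies in the image of a section. So do any two branches at one wall with different images under $\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
\begin{claim}\label{c3}
The walls incident to $\tilde c$ are the $\tilde S$ with $S$ incident to $c$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.}
Let $S$ be incident to $c$ and let $g\tilde U\not\supset\tilde S$. If $U\not\supset S$, then $c(U)$ meets $S$. If $U\supset S$, then some vertex of $S$ lies outside $g\tilde U$, and it is adjacent to $c(U)$. So $\tilde S$ is incident to $\tilde c$.

Conversely, let $g\tilde S$ be incident to $\tilde c$, with $g$ shortest in $gN_S$. Suppose that $g$ begins with $v^{\pm1}$. Then $v$ does not preserve $g\tilde S$, so $g\tilde S$ is not contained in the link $\mathcal U$ of $\bar v$. Hence $\tilde c(\mathcal U)$ meets $g\tilde S$. It also meets $\Delta$.

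The hyperplane dual to the edge from $1$ to $v^{\pm1}$ separates $1$ from $gN_S$. Associate to each vertex $kB$ the coset $kN_B$, and note that adjacent vertices have intersecting cosets. It follows that the coset of some $x\in\tilde c(\mathcal U)$ is cut by the hyperplane. By (F3), and since $x\notin\mathcal U$, we have $v\in F_x$ and $\lk(x)\subset\mathcal U$. So $\tilde c(\mathcal U)=\{x\}$ and $x\in g\tilde S$. Then $v$ preserves $g\tilde S$, a contradiction. Hence $g=1$, and $S$ is incident to $c$ by Proposition~\ref{branches}(3).

\begin{claim}\label{c4}
Let $c,d\in\Omega_S$, $p,p'\in G_S$ and $q,q'\in Q_S$. Then $(pq\,\tilde c)*_{\tilde S}(p'q'\,\tilde d)=p'q\,\widetilde{c*_Sd}$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c4}.}
Consider havens incident to $\tilde S$. The group $G_S$ does not change their values at a wall $\mathcal U\supset\tilde S$. Indeed, each generator $v$ preserves $\mathcal U$ and fixes a neighbour of $\bar v$ in the value. The group $Q_S$ does not change the other values. Indeed, either a single component of $\wD\setminus\mathcal U$ meets $\tilde S$, or $\mathcal U$ crosses $\tilde S$. In the second case $Q_S$ preserves $\mathcal U$ and fixes $\tilde S$ pointwise.

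So we may assume that $p,q,p',q'$ are trivial. The equality is clear at $g\tilde U$, except when $U\supset S$ and $g\tilde U\not\supset\tilde S$. In that case both values contain $S\setminus g\tilde U$. This proves Claim~\ref{c4}.

\medskip\noindent\emph{Proof of Part (1).}
The map $\tau$ is well defined by Claim~\ref{c3}, Lemma~\ref{havens}(4) and Proposition~\ref{branches}. The latter also shows that $\tilde S\subset\tilde T$ if and only if $S\subset T$, and likewise for crossing. So (M1) holds, and (M2) is Claim~\ref{c4}.

\medskip\noindent\emph{Proof of Part (2).}
The graph isomorphism $\Phi$ preserves walls, branches, havens, incidence and splices. Write $Q_S=F_a$. Then $a$ is the vertex of $\lk(\tilde S)$ with the smallest link. So Proposition~\ref{graph} gives a commensuration of $Q_S$ compatible with the action on branches, and kinds are preserved.

It remains to characterize chambers among havens. Let a haven be incident to a wall $S$. Let $y$ be a vertex in $\lk(S)$, or in a branch at $S$ avoiding $\lk(S)$. No wall containing $S$ contains $y$. A \emph{move} replaces the values at these walls by the components containing $y$. The result is a haven, as in Lemma~\ref{havens}(2). We show that the chambers of $\wD$ are the havens obtained from edge havens by moves.

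Edge havens are chambers. By the proof of Claim~\ref{c4}, a move of $\tilde c$ at $\tilde S$ yields $q\tilde d$, where $q\in Q_S$ and $d$ is obtained from $c$ by a move in $\Delta$. Conversely, each move in $\Delta$ lifts. Finally, moves allow us to pass from any chamber in an $S$-panel of $\Delta$ to any other. One first moves to the required branch $C$, and then uses the connectedness of $X_C$ and induction on larger walls. Since the complex of Proposition~\ref{model} is connected, every chamber is reached.

\medskip\noindent\emph{Proof of Part (3).}
The maps $c\mapsto g\tilde c$ are sections. After translating, two branches as in the statement are $\tilde C$ and $q\tilde C'$, with $C\neq C'$ branches at $S$ and $q\in Q_S$. Put $s(c)=q\tilde c$ if $c(S)=C'$, and $s(c)=\tilde c$ otherwise. Let $T$ be a wall.
\begin{itemize}
\item If $T\subset S$, then $q\in Q_T$ and $c(S)$ belongs to the $L_T$-part of $c$. If moreover $T\ne S$, then $c(S)=C'$ occurs only in the branch at $T$ containing $\lk(S)$, whose lift is fixed by $q$.
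\item If $T$ crosses $S$, then $q\in G_T$ and $c(S)$ belongs to the $R_T$-part.
\item Otherwise $c(S)$ is constant on $\Omega_T$.
\end{itemize}
So $s$ is well defined on walls and branches, and it is a morphism by Claims~\ref{c3} and~\ref{c4}.
\end{proof}

\section{Necessity of the criterion}\label{s5}

Suppose that $G_1=A[\Gamma_1]$ and $G_2=A[\Gamma_2]$ are commensurable. Consider the morphisms $\tau\Phi s\colon\Delta_i\to\Delta_j$, where $s$ is a section, $\phi$ is a commensuration from $G_i$ to $G_j$, and $i,j\in\{1,2\}$. Let $\MM$ be the finite set of their composites.

\begin{claim}\label{c5}
Let $\theta\in\MM$. For each chamber $c$, some $\beta\in\MM$ satisfies $\beta\theta(c)=c$. If $C,C'$ are branches at one wall and $\theta(C)\ne\theta(C')$, then some $\beta\in\MM$ satisfies $\beta\theta(C)=C$ and $\beta\theta(C')=C'$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c5}.}
Both properties pass to composites. For $\theta=\tau\Phi s$ take $\beta=\tau\Phi^{-1}s'$, with $s'$ given by Proposition~\ref{chambers}(3).

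\medskip
Choose $e\in\MM$ whose image contains as few walls, branches and chambers as possible. After composing and taking a power, $e$ is an idempotent endomorphism of $\Delta_1$. Every element of $\MM$ with source $\Delta_1$ is injective on the image of $e$. Put $e_1=e$ and $e_2=e\theta_0$, for some $\theta_0\colon\Delta_2\to\Delta_1$ in $\MM$.

To prove (a), let $c$ be a chamber of $\Delta_i$, and take $\beta$ with $\beta e_i(c)=c$. Then $\kappa=e_i\beta e$ permutes the image of $e$ and fixes $e_i(c)$. So $\kappa^n=e$ for some $n\ge2$, and $\sigma=\beta\kappa^{n-1}$ has the required properties.

Call two branches at a wall of $\wD_i$ \emph{similar} if they have the same image under $e_i\tau$.

\begin{claim}\label{c6}
Every $\Phi\colon\wD_i\to\wD_j$ preserves similarity.
\end{claim}

\noindent\emph{Proof of Claim \ref{c6}.}
Two non-similar branches at a wall have the form $s(C),s(C')$ with $e_i(C)\neq e_i(C')$. Take $\beta\in\MM$ such that $\beta e_i$ fixes $C$ and $C'$. Since $e_j\tau\Phi s\beta$ is injective on the image of $e$, the branches $\Phi s(C)$ and $\Phi s(C')$ are not similar. Now apply the same argument to $\Phi^{-1}$.

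\medskip
Fix a commensuration $\phi\colon H\to H'$ from $G_i$ to $G_j$ and a length function $\ell$. Let $x=gv$ be a translate of a cyclic vertex, with $\Phi(x)=g'v'$. There is a rational number $r(x)>0$ such that $\phi(gv^ng^{-1})=g'v'^{\pm r(x)n}g'^{-1}$ for suitable $n\neq0$. Put
\[
\ell_\phi(x)=r(x)\ell(v'),\qquad (R_\phi\ell)(v)=\E_g\,\ell_\phi(gv),
\]
where $\E_g$ is the average over $H\backslash G_i$. This average is invariant under right translations.

\begin{claim}\label{c7}
Let $C$ be a branch of $\Delta_i$, and write $C_g=\tau\Phi(g\tilde C)$. If $C$ is not variable, then $\delta(C)=\delta(C_g)$. If $C$ is variable, then $\Lambda_C(R_\phi\ell)=\E_g\,\Lambda_{C_g}(\ell)$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c7}.}
Fix $g$, and let $S=\partial C$ and $S'=\partial C_g$. At $g\tilde S$ we have an isomorphism between subgroups $U\subset Q_S$ and $U'\subset Q_{S'}$ of indices $d$ and $d'$, compatible with the bijection between branches. By Claim~\ref{c6}, it matches the branches similar to $g\tilde C$ with those similar to its image.

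For each $U$-orbit $y$ of these branches, let $f(y)$ be the index of the stabilizer in $U$ inside the stabilizer in $Q_S$. Define $f'(y)$ likewise. For each branch $D$ at $S$ with $e_i(D)=e_i(C)$, the sum of $f(y)$ over the orbits of type $D$ is $d$. The same holds for $f'$ and $d'$.

Suppose that $Q_S$ is non-abelian. Euler characteristics give $d\,\nu(S)=d'\nu(S')$. If $Q_C$ is trivial or non-abelian, then $f(y)\nu(\tau y)=f'(y)\nu(\tau\Phi y)$ for each $y$. Summing gives $\delta(C)=\delta(C_g)$.

If instead $Q_C$ is infinite cyclic, write $Q_D=\langle v_D\rangle$. Each of our branches contains exactly one vertex $x$ of $\lk(g\tilde S)$, and $f'(y)=r(x)f(y)$. Averaging over $q\in Q_S$, we obtain
\begin{equation}\label{local}
\frac1{\nu(S)}\sum_D\E_q\,\ell_\phi(gqv_D)=\frac1{d\,\nu(S)}\sum_y f'(y)\,\nu(\tau\Phi y)=\delta(C_g).
\end{equation}
Averaging over $g$ gives the claim in this case.

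Suppose that $Q_S=\langle v\rangle$. If $Q_C=Q_S$, both densities are $1$. If $Q_C$ is trivial, let $n$ and $n'$ be the numbers of terms in $\delta(C)$ and $\delta(C_g)$. Then $dn=d'n'$ and $d'=r(gv)d$. So $\ell_\phi(gv)/n=\Lambda_{C_g}(\ell)$, and we average over $g$. This proves Claim~\ref{c7}.

\medskip
Call two cyclic vertices, or two branches, of $\Delta_1\sqcup\Delta_2$ \emph{equivalent} if some $\Phi$ sends a translate of the first to a translate of the second. This is an equivalence relation, and branches with the same image in $\Delta_0=\Delta_1$ are equivalent. Choose finitely many commensurations realizing all the equivalent pairs.

Define an operator $R$ on functions of the cyclic vertices of $\Gamma_1\sqcup\Gamma_2$ as follows. On $\Gamma_i$, it is the mean of the $R_\phi$ over the chosen $\phi$ with source $G_i$. Its matrix is block diagonal, with one positive block for each equivalence class $I$. By the Perron--Frobenius theorem there is $\ell>0$ such that $R\ell=\rho_I\ell$ on each class $I$.

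Consider an equivalence class of variable branches. The forms $\Lambda_C$ for this class involve only one class $I$ of cyclic vertices. By Claim~\ref{c7},
\[
\rho_I\,\Lambda_C(\ell)=\sum_{C'}P(C,C')\,\Lambda_{C'}(\ell),
\]
where $P$ is a positive stochastic matrix indexed by the class. A positive eigenvector of such a matrix is constant. Therefore
\begin{equation}\label{equal}
\text{equivalent branches have the same density.}
\end{equation}
This proves (b). \qed

\section{Construction of a common cover}\label{s6}

Assume (a) and (b), with integer lengths.

\medskip\noindent\textbf{The two models.}
Let $\Theta_k$ be obtained from $\Delta_k$ by replacing each vertex $A$ with $\nu(F_A)$ \emph{twins}. Two new vertices are adjacent when the original ones are. Put the free group on $\{v\mid\bar v=A\}$ at one twin and the trivial group at the others. Proposition~\ref{model} gives a complex $Z_k$ with fundamental group $G_k$.

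The walls of $\Theta_k$ are the preimages of those of $\Delta_k$. So are the components of their complements, except that a one-vertex component is replaced by its twins. Thus a chamber of $\Theta_k$ is a chamber of $\Delta_k$ with a choice of twin for each one-vertex value. We regard $e_k$ as defined on $\Theta_k$, and (a) still holds, by choosing twins. We give each one-vertex branch of $\Theta_k$ volume $1$, so that densities are unchanged. All terminal branches now have volume $1$.

In (a), the map $\sigma e_i$ fixes the walls incident to $c$, by (M1). So any wall or branch can be sent to any other with the same image by a morphism $\sigma e_j$ commuting with the maps to $\Delta_0$. In particular, the branches at two walls with the same image have the same set of images. Likewise $e_k(L_C)$ depends only on $e_k(C)$. Here we use (M2), which says that a morphism acts on $L_S\times R_S$ as a product of two maps.

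\medskip\noindent\textbf{The fibre product.}
We shall choose a positive integer $m(C)$ for each branch $C$ of $\Theta_1$. A \emph{marked chamber} is a chamber $c$ of $\Theta_1$ with an index in $\{1,\dots,m(c(U))\}$ for each wall $U$ such that $c(U)$ is a branch at $U$. We regard this index as part of the value at $U$.

Let $\Omega$ be the set of pairs consisting of a marked chamber of $\Theta_1$ and a chamber of $\Theta_2$ with the same image. The labels are the pairs $p=(S_1,S_2)$ of walls with the same image. Incidence, $\prec$ and $\perp$ are required in both coordinates. The set $J_p$ consists of the walls of $\Theta_1$ containing $S_1$ and the walls of $\Theta_2$ containing $S_2$.

By (M2) and Lemma~\ref{havens}, $\Omega$ is a system, and it is non-empty by (a). By (M1), the labels incident to a point of $\Omega$ correspond bijectively to the walls incident to either coordinate, and this preserves $\prec$ and $\perp$.

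Let $n_S$ be the number of non-terminal branches at $S$. Call $S$ \emph{unsplit} if $n_S=1$ and $h_S=0$. Fix an integer $N\ge2$ such that $N/(\delta(C)\nu(C'))$ is an integer for all branches $C,C'$.

\begin{proposition}\label{cover}
There are multiplicities $m$ and edge data $E^1,E^2$ on $\Omega$ such that, for every label $p=(S_1,S_2)$, we have $|E_p^1|=|E_p^2|$, and $X_p^k$ is a connected covering of $X_{S_k}$ for $k=1,2$. These coverings respect labels and are induced by the projections and by maps $E^k_p\to E_{S_k}$.
\end{proposition}

\begin{proof}
We use induction on $S_1$, starting with the largest walls. We also arrange that $N$ divides $m(C)$ unless $\partial C$ is unsplit. Fix $p=(S_1,S_2)$. The set $L_p$ is the disjoint union, over the pairs of branches $C_1,C_2$ at $S_1,S_2$ with the same image, of $m(C_1)$ copies of a non-empty set $P=P(C_1,C_2)$. This set involves only the multiplicities already chosen. By induction, the edges with labels $\prec p$ make $P$ a covering of $X_{C_k}$, in the $k$-th structure.

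\begin{claim}\label{c8}
$P$ is connected.
\end{claim}

\noindent\emph{Proof of Claim \ref{c8}.}
We must connect its points by panels with labels $\prec p$. This is clear for terminal branches, where $P$ is a point. A \emph{rule} $\iota$ chooses an index for each branch of $\Theta_1$, and so marks every chamber.

Take a point of $P$, with first coordinate $y$. Choose $\sigma$ as in (a) through a chamber with $L_{S_1}$-part $y$, and a rule $\iota$ giving the marking of $y$. The map $z\mapsto(\iota\sigma e_2(z),z)$ sends the connected set $L_{C_2}$ to a connected subset of $P$. This subset contains all points with first coordinate $y$. Since paths in the first coordinate lift, it now suffices to connect the marked elements of $L_{C_1}$ to each other.

Each rule gives a connected set $\iota(L_{C_1})$. Let two rules differ at just one branch $D\subset C_1$, at a wall $T\supsetneq S_1$. Take $A\in\lk(T)$. It lies in $C_1$, because $A$ and $D$ are both adjacent to $T\setminus S_1$. The two markings of $y_A$ lie in one $T$-panel. This proves Claim~\ref{c8}.

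\medskip
Let $d_k$ be the degree of $P$ over $X_{C_k}$.

\begin{claim}\label{c9}
There is a number $\omega(C_1)>0$, independent of $S_2$ and $C_2$, such that $d_1=\omega(C_1)\nu(C_2)$ and $d_2=\omega(C_1)\nu(C_1)$. If $C_1$ is not terminal, then $N$ divides $d_1$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c9}.}
The degree $d_2$ counts the marked elements of $L_{C_1}$ above any given point of $e_2(L_{C_2})=e_1(L_{C_1})$. So it depends only on $C_1$, and we need to show that $d_1\nu(C_1)=d_2\nu(C_2)$.

For terminal branches all four numbers are $1$. If $Q_{C_1}$ is non-abelian, both sides equal $-\chi(P)$, which is the same for the two structures by induction. Suppose that $Q_{C_k}=\langle v_k\rangle$. The elements of $L_{C_k}$ having a one-vertex value are the $y_A$ with $A$ a twin of $v_k$. They form a fibre of $e_k$, above the same point for $k=1,2$, and for $k=1$ each has the same number $\mu$ of markings. So $d_1=\mu\ell(v_2)$ and $d_2=\mu\ell(v_1)$.

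For the last assertion, take $A\in C_1\cap\lk(S_1)$ lying over a minimal closed set. The wall $\lk(A)$ has only terminal branches, so $N$ divides $m(\{A\})$. The index at this wall varies freely in the fibre of $P$ over $y_A$. This proves Claim~\ref{c9}.

\medskip
Now define
\[
m(C_1)=\frac{t}{\omega(C_1)\,\delta(C_1)},
\]
where $t>0$ depends only on $S_1$. If $S_1$ is not unsplit, choose $t$ so that all these numbers are multiples of $N$. If $S_1$ is unsplit, its non-terminal branch $C$ has density $1$, and we take $t=\omega(C)$. Then $m(C)=1$. The other branches have $\omega=1$, and their multiplicities are integers by Claim~\ref{c9} and the choice of $N$. In both cases twins receive the same multiplicity.

By (b), the degree of $X_p^{1,-}$ over $X_{C_1}$ and the degree of $X_p^{2,-}$ over $X_{C_2}$ are, respectively,
\[
m(C_1)\omega(C_1)\sum_{C_2}\nu(C_2)=t\,\nu(S_2),\qquad
\sum_{C_1}m(C_1)\omega(C_1)\nu(C_1)=t\,\nu(S_1).
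\]
The sums run over the branches with the given image. These degrees do not depend on the branch. So we can lift the edges of $E_{S_k}$ and obtain coverings $X_p^k\to X_{S_k}$.

Both $\chi(X_p^1)$ and $\chi(X_p^2)$ equal $-t\,\nu(S_1)\nu(S_2)$ if $Q_{S_1}$ is non-abelian, and both vanish otherwise. The two graphs have the same vertices and the same number of edges with labels $\prec p$. Hence $|E_p^1|=|E_p^2|$.

It remains to check the inequality of Lemma~\ref{switch}. It is the same inequality for both structures, so we use the first. Let $d=t\,\nu(S_2)$, and let $u$ be the number of components of $X_p^{1,-}$ above non-terminal branches. Each terminal branch contributes $d$ components. By Proposition~\ref{model}(3), we need
\[
u-1\le d\,(n_{S_1}+h_{S_1}-1).
\]
Claim~\ref{c9} gives $u\le d\,n_{S_1}/2$. This suffices if $h_{S_1}\ge1$ or $n_{S_1}\ge2$. As $Q_{S_1}$ is non-trivial, the only remaining case is that $S_1$ is unsplit.

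In that case all non-terminal branches at $S_2$ have the same image, with density $1$. There is only one of them. This is clear if $Q_{S_2}$ is cyclic. Otherwise the groups $Q_{C_2}$ are non-abelian, and the equality $\sum(\operatorname{rank}Q_{C_2}-1)=\operatorname{rank}Q_{S_2}-1$ gives $n_{S_2}+h_{S_2}=1$. Since $m(C)=1$, Claim~\ref{c8} gives $u=1$. So both coverings can be chosen connected.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{criterion}.}
Necessity was proved in Section~\ref{s5}. For sufficiency, consider the projection $Z(\Omega,E^k)\to Z_k$. By Proposition~\ref{cover} and the correspondence between incident labels, edges and squares lift uniquely at each vertex. So this projection is a finite covering. By Lemma~\ref{slide}, $Z(\Omega,E^1)$ and $Z(\Omega,E^2)$ are homotopy equivalent. The fundamental group of one component is therefore isomorphic to a finite index subgroup of both $G_1$ and $G_2$. \qed

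\section{Trees and reduction to the connected case}\label{s7}

\noindent\textbf{Proof of Theorem \ref{trees}.}
The reduced graph of $T$ is obtained from $T^\circ$ by attaching a pendant vertex $v^\perp$ at each vertex $v$. Its walls are the sets $\{v\}$ and $\lk(v)$ with $v\in T^\circ$, and its chambers are the edge havens. The only branch at $\lk(v)$ is $\{v\}$. The wall $\{v\}$ has volume $\deg_Tv-1$. Its branches are $\{v^\perp\}$ and, for each neighbour $w\in T^\circ$ of $v$, a branch of volume $\ell(w)$. Morphisms between such reduced graphs are induced by the graph homomorphisms between the trees $T^\circ$.

If the groups are commensurable, apply Theorem~\ref{criterion} with $\Delta_0=\Delta_1$. Let $O$ be the common image of $T^\circ$ and $T'^\circ$. The maps to $O$ are locally surjective by (a), and the densities give $\lambda$ by (b).

Conversely, suppose that both trees cover $(O,\lambda)$. Let $\Delta_0$ be the reduced graph of the tree obtained by adding a leaf at each vertex of $O$. The maps to $O$ are locally surjective and $O$ is a tree, so there is a section through every edge. This gives (a), and the covering equations give (b). \qed

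\medskip
For free products we need to know when the index of a subgroup is determined by its isomorphism type. A \emph{star} is a graph $K_{1,n}$ with $n\ge1$.

\begin{lemma}\label{index}
If $\Gamma$ is admissible and is not a star, then isomorphic finite index subgroups of $A[\Gamma]$ have the same index.
\end{lemma}

\begin{proof}
The Euler characteristic of $A[\Gamma]$ is the first Betti number of $\Gamma$, so we may assume that $\Gamma$ is a tree. Apply Section~\ref{s5} to two copies $\Gamma_1,\Gamma_2$ of $\Gamma$. An oriented edge $(v,w)$ of $\Gamma_i^\circ$ corresponds to a branch at $\{v\}$. Fix an equivalence class of such edges. The reversed edges also form a class. Let $M_i$ be the sum of $\ell(v)\ell(w)$ over the edges of our class in $\Gamma_i$.

Let $\phi\colon H\to H'$ be a commensuration from $G_1$ to $G_2$. Count the orbits of edges, each weighted by the index of its stabilizer in the corresponding $\Z^2$. Since $\phi$ multiplies this index by $r(gv)r(gw)$, we get
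\[
[G_2:H']\,M_2=[G_1:H]\;\E_g\sum_{(v,w)}\ell_\phi(gv)\,\ell_\phi(gw).
\]
Average over $Q_{\{v\}}$, which fixes $v$. By \eqref{local} and \eqref{equal}, this replaces $\ell_\phi(gw)$ by $\ell(w)$. Averaging over $Q_{\{w\}}$ then replaces $\ell_\phi(gv)$ by $\ell(v)$. So $[G_2:H']M_2=[G_1:H]M_1$. The ratio of the indices is thus independent of $\phi$, and it is $1$ for the identity.
\end{proof}

The groups of stars are $\Z^2$ and the products of $\Z$ with a non-abelian free group. They form two commensurability classes among the groups of connected triangle-free graphs with an edge. On each other class, Lemma~\ref{index} gives a function $\operatorname{vol}$, unique up to scale, which is multiplied by the index when passing to a finite index subgroup.

\begin{proposition}\label{free}
Let $G=K_1*\dots*K_k*F$, where the $K_i$ are groups of connected triangle-free graphs with an edge, $F$ is free of rank $n$, $k\ge1$ and $k+n\ge2$. Let $G'$ be of the same form. Then $G$ and $G'$ are commensurable if and only if the same commensurability classes occur among their factors $K_i$ and, for each class not given by stars, the number
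\[
\frac1{k+n-1}\sum_{K_i\text{ in the class}}\operatorname{vol}(K_i)
\]
is the same for both.
\end{proposition}

\begin{proof}
The $K_i$ are one-ended. By the Kurosh theorem, a subgroup of index $d$ in $G$ is a free product of a free group of rank $n_0$ and of $k_0$ finite index subgroups of conjugates of the $K_i$. For each $i$ the indices add up to $d$, and $k_0+n_0-1=d(k+n-1)$. Necessity follows from the uniqueness of the Grushko decomposition.

Conversely, choose for each class a group $K$ which embeds with finite index $j_i\ge2$ in all the factors of $G$ and $G'$ in that class. We want $\sum(1/j_i)/(k+n-1)$, summed over the class, to be the same for $G$ and $G'$. For classes not given by stars this is the hypothesis. For the others, we may take $K$ to be the group of a star. It is isomorphic to subgroups of itself of every index, so we can rescale the $j_i$ on each side.

Choose $d,d'$ divisible by all these indices, with $d(k+n-1)=d'(k'+n'-1)$. Apply Lemma~\ref{switch} to complexes for the $K_i$ joined by $k+n-1$ edges. It applies because $k+n-1\ge k/2$. We obtain a subgroup of index $d$ in $G$ which is a free product of a free group and of $d/j_i$ copies of the relevant $K$ for each $i$. The analogous subgroup of $G'$ is isomorphic to it.
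\end{proof}

\noindent\textbf{Proof of Theorem \ref{algorithm}.}
Cohomological dimension and the number of ends are commensurability invariants of torsion-free finitely generated groups. So we may assume that $\Gamma'$ is triangle-free. Free groups and $\Z^2$ are treated directly.

If both graphs are admissible, list the finitely many pairs of morphisms $e_1,e_2$ to $\Delta_1$. For each pair, (a) is a finite check, and (b) asks for a positive solution of a rational linear system. So Theorem~\ref{criterion} decides this case.

The remaining case is that of Proposition~\ref{free}. We sort the factors into classes by the previous case. When two factors are commensurable, a search through their finite index subgroups and the homomorphisms between these finds a commensuration. Its indices give the ratio of the volumes. \qed

\end{document}
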